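\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Mean ergodicity without reflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable non-reflexive Banach space on which every power-bounded operator is mean ergodic. This answers the power-bounded form of Sucheston's question in the negative. On the same space every well-bounded operator is of type (B). The proof uses bounded semivariation with respect to a locally convex topology on the algebra of operators. A related argument gives a separable reflexive space of infinite dimension on which all $C_0$-semigroups have bounded generators. In particular, the maximal regularity property does not characterise Hilbert spaces among separable Banach spaces.
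\end{abstract}
\maketitle

\section{Introduction}

The mean ergodic theorem is one of the oldest links between the asymptotics of linear operators and the geometry of Banach spaces. An operator $T$ on a Banach space $X$ is \emph{power-bounded} if $\sup_n\|T^n\|<\infty$, and \emph{mean ergodic} if the means
\[
M_n(T)\coloneqq\frac1n\sum_{k=0}^{n-1}T^k,\quad n\in\N,
\]
converge strongly. Lorch \cite{lorch} proved that on a reflexive space the first property implies the second, and Sucheston \cite{sucheston} asked in 1976 for a converse. If mean ergodicity is assumed only for contractions, the converse fails, as Fonf, Lin and Wojtaszczyk \cite{flw2010} showed by a renorming. Renorming has no effect on the power-bounded form of the question: \emph{is a Banach space reflexive if all of its power-bounded operators are mean ergodic?}

The answer is affirmative for Banach lattices by Emel'yanov \cite{emelyanov}, and for spaces with a Schauder basis by Fonf, Lin and Wojtaszczyk \cite{flw2001}. It is also affirmative if the hypothesis is imposed on all closed subspaces \cite{flw2001}. Mugnolo \cite{mugnolo} obtained an analogue for $C_0$-semigroups on spaces with a basis. To our knowledge, the general case has remained open. We show that the answer is negative.

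Our approach has a parallel in the treatment of continuous maximal regularity by Kruse and Schwenninger \cite{ks}, which extends work of Travis \cite{travis}. There, continuity in time is characterised by bounded semivariation of an integrator, and the semivariation is measured in a locally convex topology that may be coarser than a norm topology. We consider bounded semivariation on the algebra $\LL(X)$ with the topology of compact convergence. If $\dim X''/X=1$, then every $S\in\LL(X)$ acts on $X''/X$ as a scalar $\chi(S)$. For separable $X$, it turns out that $\chi$ is continuous along all strongly continuous paths precisely if it is the limit of a sequence of finite traces of bounded semivariation. In that case the mean ergodic theorem holds on $X$.

The construction of a space to which this criterion applies needs further tools. The trace estimate behind the semivariation bound is the one of Enflo \cite{enflo} and Davie \cite{davie}. To make the traces converge to $\chi$, we couple Davie's space to James' space \cite{james}. The coupling uses the coding of Maurey and Rosenthal \cite{mr}, with cancelling pairs as in Gowers and Maurey \cite{gm}. The bidual is controlled by the diagonal argument of Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{dfjp}.

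Section~\ref{s:notions} fixes the terminology. Section~\ref{s:char} contains the characterisation by bounded semivariation and its ergodic consequence. The space is built in Section~\ref{s:space}, and our main result is Theorem~\ref{t:main}. It also settles the question, studied in \cite{cd,dd}, whether a non-reflexive space can have only well-bounded operators of type (B), see Corollary~\ref{c:wb}. In Section~\ref{s:mr} we apply continuity of a character to maximal regularity. Theorem~\ref{t:mr} shows that the characterisation of Hilbert spaces by Kalton and Lancien \cite{kl} does not extend to all separable spaces. That section relies on theorems of Argyros--Motakis and Szankowski, which are not used elsewhere. The facts we need about Davie's space are proved in Appendix~\ref{a:davie}.

\section{Notions and preliminaries}\label{s:notions}

All spaces are complex unless stated otherwise, and $\N=\{1,2,\dots\}$. We regard a Banach space $X$ as a subspace of its bidual $X''$. We write $\LL_c(X)$ for the algebra $\LL(X)$ of bounded operators equipped with the seminorms
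\[
p_K(S)\coloneqq\sup_{x\in K}\|Sx\|,\quad K\subset X\text{ compact}.
\]
On norm-bounded sets this topology agrees with the strong operator topology. A linear map from $\LL(X)$ into a finite-dimensional space is called \emph{$\gamma$-continuous} if it is continuous on norm-bounded sets for the strong operator topology. This is continuity for the associated mixed topology (cf.~\cite[Appendix A]{ks}). A \emph{finite trace} is a functional $S\mapsto\sum_{k=1}^m x_k'(Sx_k)$ with $x_k\in X$ and $x_k'\in X'$. The finite traces are exactly the linear functionals that are continuous for the strong operator topology.

The space $X$ is \emph{quasi-reflexive of order $d$} if $\dim X''/X=d<\infty$. For $S\in\LL(X)$ let $\rho(S)$ be the operator induced by $S''$ on $X''/X$. Then $\rho$ is a unital algebra homomorphism, and by Gantmacher's theorem its kernel consists of the weakly compact operators. If $d=1$, we write $\rho(S)=\chi(S)\id$ and call $\chi$ the \emph{character of $X$}.

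Let $\mathcal S\subset\LL(X)$ be a norm-bounded commutative semigroup under composition. We call $\mathcal S$ \emph{mean ergodic} if $X=F(\mathcal S)\oplus N(\mathcal S)$, where
\[
F(\mathcal S)\coloneqq\bigcap_{T\in\mathcal S}\ker(\id-T),\qquad
N(\mathcal S)\coloneqq\overline{\operatorname{span}}\bigcup_{T\in\mathcal S}\ran(\id-T).
\]
For the powers of one operator, and for a bounded $C_0$-semigroup, this is equivalent to strong convergence of the Ces\`aro means (see \cite[\S2.1]{krengel} and \cite[Sect.~V.4]{en}).

We need the bounded semivariation of \cite[Sect.~2]{ks}, a notion due to H\"onig, only for sequences of functionals.

\begin{defn}
Let $U$ be a locally convex space. A sequence $(\beta_n)_{n\in\N}$ in $U'$ is of \emph{bounded semivariation} on $U$ if there is a continuous seminorm $p$ on $U$ such that
\[
SV_p\coloneqq\sup\Bigl\{\Bigl|\sum_{n=1}^m(\beta_{n+1}-\beta_n)(u_n)\Bigr|\;:\;m\in\N,\ p(u_n)\le1\text{ for }n\le m\Bigr\}<\infty.
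\]
\end{defn}

The next statement is the discrete counterpart of the continuity of the Riemann--Stieltjes integral in \cite[Proposition 2.2]{ks}.

\begin{prop}\label{p:sv}
If $(\beta_n)$ is of bounded semivariation on $U$, then it converges pointwise to a continuous linear functional on $U$.
\end{prop}
\begin{proof}
Taking for $u_n$ suitable scalar multiples of one vector $u$ gives
\[
\sum_{n=1}^\infty|(\beta_{n+1}-\beta_n)(u)|\le SV_p\,p(u).
\]
Hence the limit $\beta$ exists, and $|\beta(u)|\le|\beta_1(u)|+SV_p\,p(u)$.
\end{proof}

\section{Bounded semivariation and mean ergodicity}\label{s:char}

We begin with the equivalence between continuity in time and bounded semivariation. It plays the role that \cite[Theorem 4.11]{ks} has for convolutions.

\begin{thm}\label{t:sv}
Let $X$ be a separable Banach space which is quasi-reflexive of order one, with character $\chi$. The following statements are equivalent.
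\begin{enumerate}
\item[(a)] For every strongly continuous $S\colon[0,1]\to\LL(X)$ the function $t\mapsto\chi(S(t))$ is continuous.
\item[(b)] $\chi$ is $\gamma$-continuous.
\item[(c)] $\chi$ is the pointwise limit of a sequence of finite traces which is of bounded semivariation on $\LL_c(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition~\ref{p:sv} gives (c)$\Rightarrow$(b), and the uniform boundedness principle gives (b)$\Rightarrow$(a).

(a)$\Rightarrow$(b) As $X$ is separable, the strong operator topology is metrisable on bounded sets. If $S_n\to S_0$ strongly, put $S(1/n)\coloneqq S_n$ and $S(0)\coloneqq S_0$, and interpolate affinely. Then (a) yields $\chi(S_n)\to\chi(S_0)$.

(b)$\Rightarrow$(c) By Grothendieck's completeness theorem \cite[IV.6.2]{schaefer}, $\chi$ is a uniform limit of finite traces on the unit ball of $\LL(X)$. Choose finite traces $\beta_n$ with $\|\chi-\beta_n\|\le4^{-n}$.

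Let $P$ be a bounded projection of $X''$ onto $X$. Every $R\in\LL(X;X'')$ is the sum of $PR\in\LL(X)$ and the operator $(\id-P)R$ of rank at most one. By Goldstine's theorem, the latter is a pointwise weak$^*$ limit of operators on $X$ of no larger norm. Since $\LL(X;X'')$ is the dual of the projective tensor product of $X'$ and $X$, the projective norm of a tensor is at most $2\|P\|+1$ times the norm of the associated finite trace. So there are $C>0$ and finite representations
\[
(\beta_{n+1}-\beta_n)(S)=\sum_k x_{n,k}'(Sx_{n,k}),\quad \sum_k\|x_{n,k}'\|\le C2^{-n},\quad\|x_{n,k}\|\le2^{-n}.
\]
The vectors $x_{n,k}$ together with $0$ form a compact set $K$, and $SV_{p_K}\le C$.
\end{proof}

The point of $\gamma$-continuity is that it can replace reflexivity in the mean ergodic theorem.

\begin{prop}\label{p:erg}
Let $X$ be a quasi-reflexive Banach space for which $\rho$ is $\gamma$-continuous. Then every bounded commutative semigroup $\mathcal S\subset\LL(X)$ is mean ergodic.
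\end{prop}
\begin{proof}
Write $F=F(\mathcal S)$ and $N=N(\mathcal S)$. The convex hull $\mathcal C$ of $\mathcal S\cup\{\id\}$ is a commutative semigroup, bounded by some $M$. We direct it by setting $A\le B$ if $B\in A\mathcal C$, and denote the resulting net by $(A_\alpha)$. For $T\in\mathcal S$ and $A_\alpha\ge M_n(T)$ we have $\|A_\alpha(\id-T)\|\le2M^2/n$. Thus
\begin{equation}\label{e:net}
\|A_\alpha(\id-T)\|\to0,\quad T\in\mathcal S.
\end{equation}
It follows that $A_\alpha\to0$ strongly on $N$, whereas $A_\alpha=\id$ on $F$. Hence $\|u\|\le M\|u+w\|$ for $u\in F$ and $w\in N$, so the sum $F\oplus N$ is direct and closed.

After passing to a subnet, the weak$^*$ limit $Qx\coloneqq\lim_\alpha A_\alpha x\in X''$ exists for every $x\in X$. By \eqref{e:net} we have $T''Qx=Qx$ for all $T\in\mathcal S$, and hence for all $T\in\mathcal C$. Since $x-A_\alpha x\in N$, we also have
\begin{equation}\label{e:Q}
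(Qx)(x')=x'(x),\quad x'\in N^\perp.
\end{equation}
If $Qx\in X$, these two facts give $Qx\in F$ and $x-Qx\in N$. So $F\oplus N$ contains the kernel of the linear map $x\mapsto Qx+X\in X''/X$ and has finite codimension. Consequently, there are bounded projections $P_F$ and $P_N$ onto $F$ and $N$ such that $\id-P_F-P_N$ has finite rank.

The bounded net $(A_\alpha P_N)$ converges strongly to $0$. By $\gamma$-continuity,
\[
\rho(A_\alpha)=\rho(P_F)+\rho(A_\alpha P_N)\to\rho(P_F).
\]
Let $x\in X$. The class $Qx+X$ is fixed by every $\rho(A_\alpha)$, and therefore by $\rho(P_F)$. This means that $u\coloneqq Qx-P_F''Qx$ belongs to $X$. Both terms are fixed by $T''$ for all $T\in\mathcal S$, so $u\in F$. For $x'\in(F\oplus N)^\perp$ we have $P_F'x'=0$, and \eqref{e:Q} yields
\[
x'(x)=(Qx)(x')=x'(u)+(Qx)(P_F'x')=0.
\]
By the Hahn--Banach theorem, $x\in F\oplus N$.
\end{proof}

If $X$ is not reflexive and $\rho$ is $\gamma$-continuous, then no sequence of weakly compact operators converges strongly to $\id$. In particular, $X$ has no basis, in agreement with \cite{flw2001}.

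\section{A non-reflexive mean ergodic space}\label{s:space}

The construction has two building blocks. The first is Davie's space, see Appendix~\ref{a:davie}.

\begin{prop}[Davie \cite{davie}]\label{p:davie}
There are a separable reflexive Banach space $Z$, a biorthogonal system $(z_{n,i},z_{n,i}')$ in $Z\times Z'$, indexed by $n\in\N$ and $1\le i\le2^n$, and $C>0$ with the following properties.
\begin{enumerate}
\item[(a)] $\|\sum_n a_nz_{n,i_n}\|\le2\|a\|_{\ell^2}$ for all finitely supported $a$ and all choices of $i_n$.
\item[(b)] $\sum_n\max_i|z_{n,i}'(z)|^2\le\|z\|^2$ for all $z\in Z$.
\item[(c)] Put $Z_n\coloneqq\operatorname{span}\{z_{n,i}:i\le2^n\}$. For each $n$ there are a finite set $G_n$ and elements $y_{n,g}\in Z_n+Z_{n+1}$, $y_{n,g}'\in Z'$ for $g\in G_n$ such that $\|y_{n,g}\|\le C\sqrt n\,2^{-n/2}$, $\|y_{n,g}'\|\le1$ and
\[
2^{-n-1}\sum_i z_{n+1,i}'\otimes z_{n+1,i}-2^{-n}\sum_i z_{n,i}'\otimes z_{n,i}
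=\frac1{|G_n|}\sum_{g\in G_n}y_{n,g}'\otimes y_{n,g}.
\]
\end{enumerate}
\end{prop}

The second is James' space $J$. For a finite interval $I\subset\N$ put $s_I(x)\coloneqq\sum_{k\in I}x_k$. Then $J$ is the completion of the finitely supported sequences under
\[
\|x\|_J\coloneqq\sup\Bigl\{\Bigl(\sum_{l=1}^m|s_{I_l}(x)|^2\Bigr)^{1/2}:m\in\N,\ I_1<\dots<I_m\Bigr\}.
\]
It is quasi-reflexive of order one \cite{james}. The unit vectors $e_k$ have no weakly convergent subsequence, because they tend to $0$ coordinatewise and the continuous functional $x\mapsto\sum_kx_k$ equals $1$ on each of them. For finitely supported vectors, $x<y$ means that the support of $x$ lies to the left of the support of $y$. A \emph{probability vector} is a convex combination of unit vectors.

\begin{defn}
Let $n\in\N$. A \emph{functional of type $n$} and a \emph{vector of type $n$} are elements of $J'$ and $J$ of the form
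\[
v'=2^{-n^2}\sum_{l=1}^{4^{n^2}}s_{I_l}\qquad\text{and}\qquad v=2^{-n^2}\sum_{l=1}^{4^{n^2}}(c_{2l-1}-c_{2l}),
\]
where $I_1<I_2<\dots$ are non-empty finite intervals and $c_1<c_2<\dots$ are probability vectors. If each $I_l$ is the smallest interval containing the support of $c_{2l-1}$, we say that $v'$ is \emph{associated} with $v$. In that case $v'(v)=1$.
\end{defn}

\begin{prop}\label{p:james}
Let $v'$ be a functional of type $m$.
\begin{enumerate}
\item[(a)] $\|v'\|\le1$ and $|v'(e_k)|\le2^{-m^2}$ for all $k$.
\item[(b)] $|v'(v)|\le2^{1-|m^2-n^2|}$ for every vector $v$ of type $n$.
\item[(c)] If $v_1<\dots<v_L$ are vectors of arbitrary types, then $\|\sum_kv_k\|_J^2\le4L$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from the Cauchy--Schwarz inequality and the disjointness of the intervals. Let $v$ be of type $n$ and $w\coloneqq2^{n^2}v$. The partial sums of $w$ lie in $[0,1]$, and its $\ell^1$-norm is $2\cdot4^{n^2}$. Hence, for disjoint intervals $I_l$,
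\[
|s_{I_l}(w)|\le1,\qquad\sum_l|s_{I_l}(w)|\le2\cdot4^{n^2}.
\]
Thus $|v'(v)|\le2^{-m^2-n^2}\min\{4^{m^2},2\cdot4^{n^2}\}$, which proves (b). The same two inequalities give $\|v\|_J^2\le2$. In (c) the coordinates of each $v_k$ sum to zero, so for every interval $I$ at most two of the numbers $s_I(v_k)$ are non-zero. Therefore $\|\sum_kv_k\|_J^2\le2\sum_k\|v_k\|_J^2\le4L$.
\end{proof}

We shall combine part (b) with the estimate
\begin{equation}\label{e:types}
\sum_{m\ne n}2^{1-|m^2-n^2|}\le4\sum_{n\ge2}(n-1)2^{1-2n}=\frac89.
\end{equation}

Let $X_0\coloneqq J\oplus_2Z$, with norm $\|\cdot\|_0$. We regard $J$ and $Z$ as subspaces of $X_0$, and extend functionals on either summand by zero on the other. A \emph{letter} is a triple $d=(n,i,v')$, where $n\in\N$, $1\le i\le2^n$ and $v'$ is a functional of type $n$. We call $n$ its \emph{level} and put
\[
f_d\coloneqq z_{n,i}'+v'\in X_0',\qquad\text{so that }\|f_d\|\le2.
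\]
There are countably many letters. So we can fix pairwise disjoint infinite sets $\Lambda(j,w)\subset\N$, indexed by $j\in\N$ and by the finite, possibly empty, sequences $w$ of letters.

\begin{defn}
Let $j\in\N$. A sequence $(d_1,\dots,d_{16^j})$ of letters is \emph{$j$-special} if for each $k$ the level of $d_k$ belongs to $\Lambda(j,(d_1,\dots,d_{k-1}))$. For $x\in X_0$ set
\[
q_j(x)\coloneqq2^{-j}\sup\Bigl\{\Bigl|\sum_{k=1}^{16^j}f_{d_k}(x)\Bigr|:(d_k)\text{ is $j$-special}\Bigr\}.
\]
We define
\[
\X\coloneqq\Bigl\{x\in X_0:\|x\|^2\coloneqq\|x\|_0^2+\sum_{j=1}^\infty q_j(x)^2<\infty\Bigr\}.
\]
\end{defn}

Each $q_j$ is a continuous seminorm on $X_0$. The levels within one special sequence are distinct, since the sets $\Lambda(j,w)$ are disjoint.

\begin{prop}\label{p:space}
The space $\X$ has the following properties.
\begin{enumerate}
\item[(a)] $\|e_k\|\le2$ for all $k$, and $\|y\|\le2\|y\|_0$ for all $n$ and $y\in Z_n+Z_{n+1}$.
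\item[(b)] $\X$ is a separable Banach space which is quasi-reflexive of order one.
\item[(c)] For every choice of indices $i_n$ the sequence $(z_{n,i_n})_n$ is weakly null in $\X$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) As the levels in a special sequence are distinct, we have
\[
q_j(e_k)\le2^{-j}\sum_m2^{-m^2}\le2^{-j}\qquad\text{and}\qquad q_j(y)\le2^{1-j}\|y\|_0.
\]
Both assertions follow.

(b) Let $X_j$ be the completion of $X_0/\ker q_j$ under $q_j$, and let $u_j\colon X_0\to X_j$ be the canonical map. Then $\X$ is isometric to the closed subspace
\[
\Delta\coloneqq\{(x_j)_{j\ge0}:x_j=u_jx_0\text{ for all }j\ge1\}
\]
of the separable Banach space $(\bigoplus_{j\ge0}X_j)_{\ell^2}$. Its bidual is the weak$^*$ closure of $\Delta$ in $(\bigoplus_{j\ge0}X_j'')_{\ell^2}$. Every element $(\xi_j)$ of this closure satisfies the weak$^*$ closed conditions $\xi_j=u_j''\xi_0$. Hence it belongs to $\Delta$ as soon as $\xi_0\in X_0$. For the inclusion $\iota\colon\X\to X_0$ this says
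\begin{equation}\label{e:taub}
\xi\in\X'',\ \iota''\xi\in X_0\quad\Longrightarrow\quad\xi\in\X.
\end{equation}
Thus $\dim\X''/\X\le\dim X_0''/X_0=1$. The sequence $(e_k)$ is bounded in $\X$ and has no subsequence which converges weakly in $X_0$. So $\X$ is not reflexive.

(c) By \eqref{e:taub} the map $\iota''$ is injective, so $\iota'(X_0')$ is norm dense in $\X'$. The sequence is bounded in $\X$ by (a), and weakly null in $X_0$ by Proposition~\ref{p:davie}~(a). This proves the claim.
\end{proof}

We now consider the finite traces
\[
\beta_n(S)\coloneqq2^{-n}\sum_{i=1}^{2^n}z_{n,i}'(Sz_{n,i}),\quad S\in\LL(\X).
\]

\begin{prop}\label{p:trace}
The sequence $(\beta_n)$ is of bounded semivariation on $\LL_c(\X)$. Its pointwise limit $\beta$ satisfies $\beta(\id)=1$.
\end{prop}
\begin{proof}
By Propositions~\ref{p:davie}~(c) and \ref{p:space}~(a), the set
\[
K\coloneqq\{0\}\cup\{n^2y_{n,g}:n\in\N,\ g\in G_n\}
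\]
is compact in $\X$, and
\[
|(\beta_{n+1}-\beta_n)(S)|=\frac1{|G_n|}\Bigl|\sum_{g\in G_n}y_{n,g}'(Sy_{n,g})\Bigr|\le n^{-2}p_K(S).
\]
So $SV_{p_K}\le\sum_nn^{-2}$, and Proposition~\ref{p:sv} applies. Finally, $\beta_n(\id)=1$ for all $n$.
\end{proof}

So far the coupling has played no role. On $X_0$ the corresponding functional takes the value $1$ at the projection onto $Z$, which is weakly compact. The seminorms $q_j$ exclude all operators of this kind.

\begin{prop}\label{p:key}
If $S\in\LL(\X)$ is weakly compact, then $\beta(S)=0$.
\end{prop}
\begin{proof}
Suppose not. After scaling we have $\beta(S)=2$. For all large $n$ there is then an index $i_n$ such that $z_n\coloneqq z_{n,i_n}$ and $z_n'\coloneqq z_{n,i_n}'$ satisfy
\begin{equation}\label{e:diag}
\operatorname{Re}z_n'(Sz_n)\ge1.
\end{equation}
We have $Sz_n\to0$ weakly by Proposition~\ref{p:space}~(c), and $z_n'\to0$ pointwise on $X_0$ by Proposition~\ref{p:davie}~(b).

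A subsequence of $(Se_k)$ converges weakly in $\X$. By Mazur's theorem there are probability vectors $c_1<c_2<\dots$ such that $(Sc_l)$ converges in norm. Let $v_{n,r}$ be the vector of type $n$ formed from $c_{r+1},c_{r+2},\dots$, and let $v_{n,r}'$ be the associated functional. For fixed $n$,
\begin{equation}\label{e:far}
\|Sv_{n,r}\|\to0\quad\text{and}\quad v_{n,r}'\to0\text{ pointwise on }X_0\qquad(r\to\infty).
\end{equation}
The second assertion holds because these functionals are uniformly bounded and eventually vanish on any given finitely supported vector.

Fix $j\in\N$ and put $L\coloneqq16^j$ and $\varepsilon\coloneqq1/(8L)$. We choose a $j$-special sequence $(d_k)$ and vectors $v_1<\dots<v_L$ by recursion. Given $d_1,\dots,d_{k-1}$, we first take $n_k\in\Lambda(j,(d_1,\dots,d_{k-1}))$ so large that \eqref{e:diag} holds for $n=n_k$ and
\[
|f_{d_l}(Sz_{n_k})|\le\varepsilon,\qquad|z_{n_k}'(Sz_{n_l})|\le\varepsilon\qquad(l<k).
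\]
By \eqref{e:far} we can then take $r$ so large that $v_k\coloneqq v_{n_k,r}$ lies to the right of $v_1,\dots,v_{k-1}$ and, with $v_k'\coloneqq v_{n_k,r}'$,
\[
\|Sv_k\|\le\varepsilon,\qquad|v_k'(Sz_{n_l})|\le\varepsilon\qquad(l\le k).
\]
We set $d_k\coloneqq(n_k,i_{n_k},v_k')$. When the recursion is complete, we put
\[
x_k\coloneqq z_{n_k}-v_k,\qquad x\coloneqq\sum_{k=1}^Lx_k\in\X.
\]

First, we bound $\|Sx\|$ from below. Our choices give $\operatorname{Re}f_{d_k}(Sx_k)\ge1-4\varepsilon$, and $|f_{d_l}(Sx_k)|\le4\varepsilon$ for $l\ne k$. Hence
\begin{equation}\label{e:lower}
\|Sx\|\ge q_j(Sx)\ge2^{-j}(L-4\varepsilon L^2)=2^{-j-1}L.
\end{equation}

Second, we bound $\|x\|$ from above. Propositions~\ref{p:davie}~(a) and \ref{p:james}~(c) give $\|x\|_0^2\le8L$. Let $h\in\N$, and let $(\tilde d_l)$ be any $h$-special sequence, with levels $m_l$. We split the sum $\sum_{l,k}f_{\tilde d_l}(x_k)$ into two parts.

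If $m_l\ne n_k$, then $|f_{\tilde d_l}(x_k)|\le2^{1-|m_l^2-n_k^2|}$ by biorthogonality and Proposition~\ref{p:james}~(b). Each pair of levels occurs at most once. By \eqref{e:types} these terms contribute at most $1$ in total.

If $m_l=n_k$, then the disjointness of the sets $\Lambda(\cdot,\cdot)$ forces $h=j$, $l=k$ and
\[
(\tilde d_1,\dots,\tilde d_{k-1})=(d_1,\dots,d_{k-1}).
\]
If also $\tilde d_k=d_k$, the term equals $z_{n_k}'(z_{n_k})-v_k'(v_k)=0$. Otherwise $k$ is the first index at which the two sequences differ. There is at most one such term, and its modulus is at most $3$.

It follows that $q_h(x)\le4\cdot2^{-h}$ for every $h$, and so $\|x\|^2\le8L+16/3\le9L$. Together with \eqref{e:lower} this yields
\[
\|S\|\ge\frac{2^{-j-1}L}{3\sqrt L}=\frac{2^j}6.
\]
Since $j$ was arbitrary, we have reached a contradiction.
\end{proof}

\begin{thm}\label{t:main}
The separable Banach space $\X$ is not reflexive, and every bounded commutative semigroup of operators on $\X$ is mean ergodic. In particular, all power-bounded operators and all bounded $C_0$-semigroups on $\X$ are mean ergodic. The same assertions hold for $\X'$ and for $\X^d$, $d\in\N$.
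\end{thm}
\begin{proof}
By Proposition~\ref{p:space}~(b), $\X$ is quasi-reflexive of order one. Let $\chi$ be its character. For $S\in\LL(\X)$ the operator $S-\chi(S)\id$ is weakly compact, so $\beta(S)=\chi(S)$ by Propositions~\ref{p:trace} and \ref{p:key}. Hence $\chi$ is $\gamma$-continuous by Theorem~\ref{t:sv}, and Proposition~\ref{p:erg} applies. It also applies to $\X^d$, where $\rho$ maps an operator matrix $(S_{kl})$ to the scalar matrix $(\chi(S_{kl}))$.

The dual $\X'$ is again separable and quasi-reflexive of order one. On $\LL(\X')$ consider the finite traces
\[
\tilde\beta_n(S)\coloneqq2^{-n}\sum_i(Sz_{n,i}')(z_{n,i}).
\]
They equal $1$ at $\id$. They are of bounded semivariation by the proof of Proposition~\ref{p:trace}, now with the compact set formed by $0$ and the functionals $n^2\|y_{n,g}\|y_{n,g}'$.

Let $S\in\LL(\X')$ be weakly compact, and let $P$ be a bounded projection of $\X''$ onto $\X$. Then $R\coloneqq PS'|_{\X}$ is weakly compact and
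\[
|\tilde\beta_n(S)-\beta_n(R)|\le\max_i\|(\id-P)S'z_{n,i}\|.
\]
The right-hand side tends to $0$ by Proposition~\ref{p:space}~(c), since $\id-P$ has rank one. So $\tilde\beta_n(S)\to\beta(R)=0$. Thus $(\tilde\beta_n)$ converges to the character of $\X'$, and we conclude as before.
\end{proof}

In contrast to the example in \cite{flw2010}, all contractions on $\X$ are mean ergodic for \emph{every} equivalent norm. The spaces $\X^d$ give examples of every finite order of quasi-reflexivity.

An operator $T\in\LL(X)$ is \emph{well-bounded} if, for some interval $[a,b]$, its polynomial calculus extends to a bounded homomorphism $\Phi\colon\mathrm{AC}[a,b]\to\LL(X)$ on the absolutely continuous functions. It is of \emph{type (B)} if
\begin{equation}\label{e:B}
Tx=bx-\int_a^bE(t)x\dd t,\quad x\in X,
\end{equation}
for a \emph{spectral family} $(E(t))_{t\in\R}$. This means a bounded family of projections which is strongly right-continuous, has strong left limits, satisfies $E(s)E(t)=E(\min\{s,t\})$, and equals $0$ for $t<a$ and $\id$ for $t\ge b$. On reflexive spaces all well-bounded operators are of type (B). The converse was proved for large classes of spaces in \cite{cd,dd}. It fails in general.

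\begin{cor}\label{c:wb}
Every well-bounded operator on $\X$ is of type (B).
\end{cor}
\begin{proof}
Let $\mathcal D$ be the set of non-increasing Lipschitz functions $\R\to[0,1]$. We apply $\Phi$ to their restrictions, so that $\Phi(\mathcal D)$ is bounded. For $t\in\R$ let $\mathcal D_t^+$ and $\mathcal D_t^-$ consist of those $f\in\mathcal D$ which equal $1$, respectively $0$, near $t$.

By Theorem~\ref{t:main} the semigroup $\mathcal S_t\coloneqq\Phi(\mathcal D_t^+)$ is mean ergodic. Let $E(t)$ be the projection onto $F(\mathcal S_t)$ along $N(\mathcal S_t)$. We claim that for every $x\in\X$,
\begin{equation}\label{e:right}
\lim_{\delta\downarrow0}\,\sup\{\|\Phi(f)x-E(t)x\|:f\in\mathcal D_t^+,\ f(t+\delta)=0\}=0.
\end{equation}
This is clear for $x\in F(\mathcal S_t)$. It holds for $x=(\id-\Phi(g))y$ with $g\in\mathcal D_t^+$, because $f(1-g)=0$ for small $\delta$. Boundedness and density give the claim. The same argument for the semigroup $\{\Phi(1-f):f\in\mathcal D_t^-\}$ yields an operator $E^-(t)$ with
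\begin{equation}\label{e:left}
\lim_{\delta\downarrow0}\,\sup\{\|\Phi(f)x-E^-(t)x\|:f\in\mathcal D_t^-,\ f(t-\delta)=1\}=0.
\end{equation}

Let $f_{s,h}$ equal $1$ on $(-\infty,s+h]$, equal $0$ on $[s+2h,\infty)$, and be affine in between. By \eqref{e:right}, $\Phi(f_{s,h})\to E(s)$ strongly as $h\downarrow0$. This gives the boundedness of $E$, its product rule and its values outside $[a,b)$. Inserting $f_{s,h}$ with $s$ close to $t$ into \eqref{e:right} and \eqref{e:left} shows that $E(s)\to E(t)$ strongly as $s\downarrow t$, and $E(s)\to E^-(t)$ strongly as $s\uparrow t$.

Finally, consider $g_h\coloneqq\int_a^bf_{s,h}\dd s\in\mathrm{AC}[a,b]$. We have $0\le g_h(b)\le2h$ and $|g_h'|\le1$, and $g_h'=-1$ on $(a+2h,b)$. So $g_h$ tends to the function $\lambda\mapsto b-\lambda$ in $\mathrm{AC}[a,b]$. Applying $\Phi$ and using dominated convergence, we obtain \eqref{e:B}.
\end{proof}

\section{Maximal regularity on separable spaces}\label{s:mr}

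A Banach space $X$ has the \emph{maximal regularity property} if, for every analytic $C_0$-semigroup $(T(t))_{t\ge0}$ on $X$ with generator $A$, the map
\[
f\mapsto A(T*f),\qquad(T*f)(t)\coloneqq\int_0^tT(t-s)f(s)\dd s,
\]
is well-defined and bounded on $\mathrm L^p([0,r];X)$ for $1<p<\infty$ and $r>0$. Hilbert spaces have this property by de Simon \cite{desimon}. Kalton and Lancien \cite{kl} proved that, up to isomorphism, there are no other examples among spaces with an unconditional basis or among separable Banach lattices. The space $\ell^\infty$ has the property because all generators on it are bounded, by a theorem of Lotz \cite{lotz}. That theorem concerns Grothendieck spaces with the Dunford--Pettis property, and such spaces are separable only in finite dimension.

We obtain separable examples from another $\gamma$-continuous character. We use two published results.
\begin{enumerate}
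\item[(AM)] Argyros and Motakis \cite{am} constructed a separable reflexive real Banach space which admits an $\ell^1$ spreading model and has the following property. On each closed infinite-dimensional subspace, every operator is a scalar multiple of the identity plus a strictly singular operator, and every product of three strictly singular operators is compact.
\item[(Sz)] By Szankowski \cite{szankowski} (see \cite[Theorem 1.g.6]{lt}), every Banach space without non-trivial type has a closed subspace which fails the compact approximation property. That is, the identity of this subspace is not a limit of compact operators uniformly on compact sets.
\end{enumerate}
The idea of applying (Sz) inside a space with few operators was used in \cite{akp} to rule out Schauder decompositions. Semigroups on such spaces were studied in \cite{rr}.

\begin{prop}\label{p:Y}
There are a separable reflexive Banach space $Y$ without the compact approximation property and a $\gamma$-continuous unital homomorphism $\kappa\colon\LL(Y)\to\C$ such that $S$ is a Fredholm operator whenever $\kappa(S)\ne0$.
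\end{prop}
\begin{proof}
The space in (AM) contains the spaces $\ell^1_n$ uniformly, so it has no non-trivial type. Let $Y_0$ be a subspace given by (Sz), and let $Y$ be its complexification. Then $Y$ also fails the compact approximation property.

The operators $R_1+\mathrm iR_2$, with $R_1,R_2$ strictly singular on $Y_0$, form an ideal of codimension one in $\LL(Y)$. Each of its elements has a compact cube. Let $\kappa$ be the unital homomorphism with this kernel. If $\kappa(S)=1$, then $R\coloneqq\id-S$ lies in the ideal. The identity $S(\id+R+R^2)=\id-R^3$, whose factors commute, shows that $S$ is Fredholm.

Suppose that $\kappa$ is not $\gamma$-continuous. Then there is a bounded net $(S_\alpha)$ which tends strongly to $0$ and satisfies $\kappa(S_\alpha)=1$. The compact operators $(\id-S_\alpha)^3$ are uniformly bounded and tend strongly to $\id$, hence uniformly on compact sets. This is a contradiction.
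\end{proof}

\begin{thm}\label{t:mr}
Let $Y$ be as in Proposition~\ref{p:Y}.
\begin{enumerate}
\item[(a)] Every $C_0$-semigroup on $Y$ has a bounded generator.
\item[(b)] For every power-bounded $T\in\LL(Y)$ the means $M_n(T)$ converge in norm.
\item[(c)] The separable reflexive spaces $Y$ and $Y\oplus\ell^2$ have the maximal regularity property, and neither is isomorphic to a Hilbert space.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{p:Y}, a sequence in $\LL(Y)$ which converges strongly to $\id$ eventually consists of Fredholm operators. We use this in each part.

(a) If $A$ is the generator, then $n(n-A)^{-1}\to\id$ strongly. So $D(A)$ is the range of a Fredholm operator and is closed. It is also dense, and the closed graph theorem gives $A\in\LL(Y)$.

(b) By reflexivity, $M_n(T)$ converges strongly to a projection $P$. The operator $D\coloneqq\id-T+P$ is injective, and its range $\ran(\id-T)+\ran P$ is dense. This range contains the range of $\id-M_n(T)+P$, which is Fredholm for large $n$. Hence $\ran D$ has finite codimension and is therefore closed. So $D$ is invertible, and
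\[
M_n(T)-P=M_n(T)(\id-T)D^{-1}\to0
\]
in norm.

(c) Neither space has the compact approximation property, so neither is isomorphic to a Hilbert space. The maximal regularity property of $Y$ follows from (a).

Let $A$ generate an analytic $C_0$-semigroup on $X\coloneqq Y\oplus\ell^2$. After rescaling we may assume that the semigroup is exponentially stable. Let $\iota\colon Y\to X$ and $\pi\colon X\to Y$ be the canonical maps. For large $n$ the resolvent $R\coloneqq(n-A)^{-1}$ has a Fredholm compression $\pi R\iota$.

The operators on $X$ which factor through a Hilbert space form an ideal. It contains $\id-\iota\pi$ and all operators of finite rank. Hence $R$ has a two-sided inverse $G$ modulo this ideal. Put $B\coloneqq RG^2R$. Then $AB$ is bounded, $BA$ has a bounded extension $\overline{BA}$, and
\[
\id-B=VW,\qquad W\in\LL(X;H),\quad V\in\LL(H;X),
\]
for some Hilbert space $H$. For $f\in\mathrm C_c^\infty((0,r);X)$ we obtain
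\[
A(T*f)=T*(ABf)+\overline{BA}\,(T*VWf)+VWA(T*VWf).
\]
The first two terms are convolutions with bounded kernels. The map $g\mapsto WA(T*Vg)$ in the third term is the Fourier multiplier with symbol
\[
m(\xi)\coloneqq WA(\mathrm i\xi-A)^{-1}V\in\LL(H).
\]
By analyticity and exponential stability, $m(\xi)$ and $\xi m'(\xi)$ are bounded on $\R$. Mikhlin's theorem for Hilbert spaces \cite[Theorem 6.1.6]{bl} shows that this multiplier is bounded on $\mathrm L^p(\R;H)$. Thus $\|A(T*f)\|_p\le C\|f\|_p$. The estimate extends to all $f\in\mathrm L^p([0,r];X)$ by density and the closedness of $A$.
\end{proof}

The space $Y\oplus\ell^2$ carries unbounded generators, so its maximal regularity property has a different cause from that of $\ell^\infty$. In the terminology of \cite{ks}, the family $(T(t)B)_{t\in[0,r]}$ above is of bounded semivariation, and the semigroup has $\mathrm C$-maximal regularity for $(B,r)$. The remaining part of the input passes through a Hilbert space.

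Our argument depends on the failure of the compact approximation property. It does not decide the case of spaces with a basis, which was studied in \cite{kl2}.

\begin{prob}
Is every Banach space with a Schauder basis and the maximal regularity property isomorphic to a Hilbert space?
\end{prob}

\appendix
\section{Davie's space}\label{a:davie}

We recall the construction of \cite{davie}, with a norm that suits Section~\ref{s:space}.

\begin{proof}[Proof of Proposition~\ref{p:davie}]
For $n\ge0$ let $G_n$ be a cyclic group of order $3\cdot2^n$. Split its characters into $2^n$ triples, and select one character from each triple, independently and uniformly at random. Denote the selected characters by $\sigma_{n,i}$, $i\le2^n$, and the others by $\tau_{n,i}$, $i\le2^{n+1}$.

For fixed $g$, the number $2\sum_i\sigma_{n,i}(g)-\sum_i\tau_{n,i}(g)$ is a sum of $2^n$ independent centred variables of modulus at most $4$. By Hoeffding's inequality and a union bound, some selection satisfies
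\begin{equation}\label{e:d1}
\Bigl|2\sum_i\sigma_{n,i}(g)-\sum_i\tau_{n,i}(g)\Bigr|\le C_0\sqrt{n+1}\,2^{n/2},\quad g\in G_n,
\end{equation}
with an absolute constant $C_0$. Fix such selections for all $n$. The same argument with random signs gives $\varepsilon_{n,i}\in\{-1,1\}$, for $n\ge1$ and $i\le2^n$, such that
\begin{equation}\label{e:d2}
\Bigl|\sum_i\varepsilon_{n,i}\overline{\tau_{n-1,i}(g)}\sigma_{n,i}(h)\Bigr|\le C_0\sqrt{n+1}\,2^{n/2},\quad g\in G_{n-1},\ h\in G_n.
\end{equation}

Consider the separable reflexive space $(\bigoplus_{n\ge0}\ell^\infty(G_n))_{\ell^2}$ of functions on the disjoint union of the groups. For $n\ge1$ let $z_{n,i}$ equal $\tau_{n-1,i}$ on $G_{n-1}$, equal $\varepsilon_{n,i}\sigma_{n,i}$ on $G_n$, and vanish elsewhere. Let $Z$ be the closed span of these functions, and put
\[
z_{n,i}'(z)\coloneqq\frac1{|G_n|}\sum_{g\in G_n}\varepsilon_{n,i}\overline{\sigma_{n,i}(g)}z(g).
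\]
The orthogonality of characters gives biorthogonality, and (b) is immediate. On $G_n$ the function $\sum_ka_kz_{k,i_k}$ is bounded by $|a_n|+|a_{n+1}|$, where $a_0\coloneqq0$. This proves (a).

For $z\in Z$ we also have
\[
z_{n+1,i}'(z)=\frac1{|G_n|}\sum_{g\in G_n}\overline{\tau_{n,i}(g)}z(g),
\]
since both sides agree on all $z_{m,k}$. So the identity in (c) holds with $y_{n,g}'(z)\coloneqq z(g)$ and
\[
y_{n,g}\coloneqq2^{-n-1}\sum_i\overline{\tau_{n,i}(g)}z_{n+1,i}-2^{-n}\sum_i\varepsilon_{n,i}\overline{\sigma_{n,i}(g)}z_{n,i}.
\]
This function is supported on $G_{n-1}\cup G_n\cup G_{n+1}$. Its values are $O(\sqrt n\,2^{-n/2})$, by \eqref{e:d1} on $G_n$ and by \eqref{e:d2} on the other two groups. This proves (c).
\end{proof}

\end{document}
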